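\documentclass[reqno,a4paper,12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage{dsfont}
\usepackage{mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\one{\mathds{1}}
\def\X{\mathbf{X}}
\def\Y{\mathbf{Y}}
\def\W{\mathbf{W}}
\def\bv{\mathbf{v}}
\def\bh{\mathbf{h}}
\def\bg{\mathbf{g}}
\def\cI{\mathcal{I}}
\def\cT{\mathcal{T}}
\def\cZ{\mathcal{Z}}
\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}
\newcommand{\nn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rank}{\operatorname{rank}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
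\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{A profinite periodic tiling theorem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The periodic tiling conjecture predicted that a finite set which tiles a finitely generated Abelian group $G$ by translations can also do so periodically. It is false already in $\Z^3$. We prove that it becomes true, in every $G$, when periodic sets are replaced by their limits in density: every tile of $G$ measurably tiles the profinite completion of $G$. Consequently every tile admits a limit-periodic tiling with pure point diffraction, and no single translational tile, in any dimension, can enforce an irrational rotation. The same conclusion holds for multi-tilings, and for systems of integer convolution equations with a periodic right-hand side and a prescribed finite set of values. The proof rests on a new structure theorem for multiple recurrence of commuting transformations along a residue class.
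\end{abstract}

\maketitle

\section{Introduction}

Let $G=\Z^d\times G_0$, with $G_0$ a finite Abelian group. A function on $G$ is \emph{periodic} if it is invariant under a subgroup of finite index. For finitely supported $f$ we write $f*a(x)=\sum_{y\in G}f(y)a(x-y)$. A finite set $F\subset G$ is a \emph{tile} if $\one_F*\one_A=1$ for some $A\subset G$, and such an $A$ is a \emph{tiling} by $F$. Much of the study of translational tilings has been organized around the following statement; see \cite{LW} and the survey \cite{G}.

\begin{conjecture}[Periodic tiling conjecture]\label{ptc}
Every tile of $G$ admits a periodic tiling.
\end{conjecture}

The status of this conjecture is as follows.

\begin{itemize}
\item It holds in $\Z$, by Newman \cite{N}, and in $\Z^2$, by Bhattacharya \cite{B}; see also \cite{GT21}.
\item It holds in $\Z^d$ if $|F|$ is a prime or $4$, by Szegedy \cite{Sz}, and if $|F|$ is twice a prime or $9$, by Tan and Zhang \cite{TZ}.
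\item Greenfeld and Tao \cite{GT25} proved variants of it for the equation $f*a=0$ in any $G$, and for integer tilings and multi-tilings of $\Z^2$.
\item It fails in $\Z^d$ for large $d$, by Greenfeld and Tao \cite{GT24}, and in $\Z^3$, by a preprint of OpenAI \cite{O}.
\item Whether a finite set is a tile is undecidable when $G$ is part of the input, by Greenfeld and Tao \cite{GTu}, and already in $\Z^3$, by Demaine and Langerman \cite{DL}.
\end{itemize}

The counterexamples leave open the question behind the conjecture: how far from periodic can one tile force its tilings to be? They are all built from $p$-adic ``Sudoku'' puzzles, whose standard solutions become periodic after a set of arbitrarily small density is altered. Finite sets of Wang tiles can do much more. For instance, by the theorem of Mozes \cite{Mo} they can enforce a product of Fibonacci sequences, and with it an irrational rotation. Since single tiles can encode arbitrary computations, one might expect them to have the same power in high dimensions.

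We show that they do not. The approximate periodicity seen in the counterexamples is available to every tile.

Let $\overline G=\varprojlim G/mG$ be the profinite completion of $G$, with its Haar probability measure. Densities and averages on $G$ are taken along the sets $\{-N,\dots,N\}^d\times G_0$. We call a finitely valued function $a$ on $G$ \emph{limit-periodic} if, for every $\varepsilon>0$, it agrees with a periodic function outside a set of upper density at most $\varepsilon$. The \emph{diffraction} of $a$ is the measure on $\widehat G$ whose Fourier coefficient at $h\in G$ is the average of $a(\cdot+h)\overline{a(\cdot)}$, when these averages exist.

\begin{theorem}[Profinite periodic tiling theorem]\label{main}
Let $F$ be a tile of a finitely generated Abelian group $G$. Then there is a measurable set $W\subset\overline G$ with $\one_F*\one_W=1$ almost everywhere. For almost every $\omega\in\overline G$, the set
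$$A=\{v\in G:\omega+v\in W\}$$
is a limit-periodic tiling by $F$, whose diffraction is pure point and is carried by the characters of finite order.
\end{theorem}

Conjecture \ref{ptc} is exactly the assertion that $W$ can be taken both open and closed. So ``measurable'' cannot be strengthened in this way for any $d\geq3$. The primes that are needed can be read off from the size of the tile.

\begin{corollary}[A $p$-adic criterion for tiling]\label{padic}
A finite non-empty set $F\subset\Z^d$ is a tile if and only if there is a measurable subset of $\prod_{p\mid |F|}\Z_p^d$ whose translates by $F$ partition this group up to null sets.
\end{corollary}

Write $\operatorname{Tile}(F)$ for the compact space of all tilings by $F$, and $\T=\R/\Z$.

\begin{corollary}[No tile enforces an irrational rotation]\label{norot}
Let $F$ be a tile of $G$. Suppose that $\Phi\colon\operatorname{Tile}(F)\to\T$ is a Borel map and $\xi\colon G\to\T$ is a homomorphism, with $\Phi(A+v)=\Phi(A)+\xi(v)$ for all $A$ and $v$. Then $\xi$ has finite order.
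\end{corollary}

Theorem \ref{main} is a special case of the next result, which covers tilings of any level, joint tilings by several sets, and tilings of periodic subsets.

\begin{theorem}[Limit-periodic solutions of convolution equations]\label{general}
Let $G$ be a finitely generated Abelian group and let $\Sigma\subset\Z$ be finite. For $1\leq j\leq J$, let $f_j\colon G\to\Z$ be finitely supported and let $g_j\colon G\to\Z$ be periodic (and extended continuously to $\overline G$). Suppose that the system
\begin{equation}\label{system}
f_j*a=g_j\qquad(1\leq j\leq J)
\end{equation}
has a solution $a\colon G\to\Sigma$. Then some measurable $\tilde a\colon\overline G\to\Sigma$ solves \eqref{system} almost everywhere. Moreover \eqref{system} has a limit-periodic solution $G\to\Sigma$ whose diffraction is pure point and is carried by the characters of finite order.
\end{theorem}

These results come from a theorem about arbitrary measure-preserving $\Z^d$-actions (Theorem \ref{ergodic}). Its combinatorial content is illustrated by the following consequence.

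\begin{corollary}[Dense patterns with step in a residue class]\label{ramsey}
Let $A\subset\Z^d$ have positive upper density, and let $q\geq1$ and $\varepsilon>0$. There is $m\geq1$ with the following property. For every finite $P\subset\Z^d$ there are $x\in\Z^d$ and a positive integer $r=1\bmod q$ such that $x+rmv\in A$ for at least $(1-\varepsilon)|P|$ of the points $v\in P$.
\end{corollary}

The point is that $m$ does not depend on $P$. Taking $\varepsilon<1/|P|$ recovers the multidimensional Szemer\'edi theorem of Furstenberg and Katznelson \cite{FK}, which we do not assume.

Our notion of limit-periodicity is a metric one. We have not proved its topological counterpart:

\begin{question}
Does every tile of $\Z^d$ admit a tiling that is a (possibly infinite) union of cosets of subgroups of finite index?
\end{question}

\subsection{Methods of proof}

The only property of tilings that we use is the dilation lemma \cite{Tij,Sz,B,GT21,GT25}. It implies that, for a suitable $q$, sampling a solution along a grid $x+r\Z^d$ with $r=1\bmod q$ gives another solution. For $q=1$ one could then look for a grid on which the solution is constant. In general this is impossible, and we look instead for limits of grids on which it is nearly periodic.

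We formalize this in Section \ref{spec-sec} by the notion of a \emph{specialization} of a measure-preserving system. A specialization may condition on very unlikely grids, but it must keep the law of each single site. In Section \ref{tame-sec} we call a function \emph{tame} if it can be made limit-periodic by specializing, whatever specializations were performed earlier. Tameness passes to factors and extensions in both directions, even when the rank of the acting group changes. Our goal is to prove that all functions are tame, which we do by induction on $d$. There are three steps.

\begin{enumerate}
\item Functions that are polynomial along a subgroup are tame (Section \ref{poly-sec}).
\item Functions measurable with respect to one of Host's box factors \cite{H} are tame (Section \ref{box-sec}).
\item What remains behaves like independent noise on a generic grid, and can be frozen.
\end{enumerate}

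The first two steps share one mechanism. We pass to Host's system of cubes, where the alternating sum of a function $k$ over a cube is already known to be tame on a suitable set. After a specialization this sum is nearly periodic, so $k$ nearly satisfies a homogeneous difference equation. In Section \ref{stab-sec} we correct $k$ to an exact solution. Exact solutions split into simpler pieces by commutative algebra. No nilmanifolds and no inverse theorem are needed.

Several ingredients have close predecessors. The system of cubes is from \cite{H}, which follows ideas of Austin. The commutator argument in Section \ref{box-sec} is adapted from Host and Kra \cite[Section 6]{HK}. Stability theorems of the kind in Section \ref{stab-sec} were proved by Austin \cite{Au} on compact Abelian groups, and by Eisner and Tao \cite{ET} for polynomial phases; we need a version for arbitrary commuting transformations. The splitting of exact solutions is in the spirit of Kari and Szabados \cite{KS}. For a single transformation, multiple recurrence along residue classes was analyzed by Frantzikinakis \cite{Fr} using nilsystems. Measurable tilings were studied in \cite{GGRT}. Finally, replacing irrational parameters by rational ones, as in the proof of the periodicity of planar multi-tilings in \cite{GT25}, is the prototype of a specialization.

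\section{Notation}

A \emph{$\Z^d$-system} $\X=(X,\mu,T)$ is a measure-preserving action of $\Z^d$ on a standard probability space. We never assume ergodicity. All sets and functions are measurable and are taken modulo null sets. We write $T^vf=f\circ T^v$, $\partial_vf=T^vf-f$ and $e(t)=e^{2\pi it}$. If $k$ is $\T$-valued, $\one_Ek$ equals $k$ on $E$ and $0$ elsewhere.

For a subgroup $L$, let $\cI(L)$ be the $\sigma$-algebra of $L$-invariant sets. A set or function is \emph{rational} if it is measurable with respect to $\bigvee_m\cI(m\Z^d)$. By the mean ergodic theorem,
\begin{equation}\label{rat}
A\text{ is rational}\iff\inf_{m\geq1}\ \sup_{v\in\Z^d}\mu(A\triangle T^{-mv}A)=0.
\end{equation}

Let $p\colon\Z^n\to\Z^d$ be a surjective homomorphism. A \emph{factor map over $p$} from a $\Z^n$-system to a $\Z^d$-system is a measure-preserving map $\pi$ with $\pi T^v=T^{p(v)}\pi$. When we speak of factors and extensions without mentioning $p$, it is the identity. We regard functions on a factor as functions on the extension.

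A \emph{coupling} of $\mu$ is a probability measure on $X^{\Z^d}$ under which each coordinate $x_v$ has law $\mu$. The couplings form a compact convex set for the topology of convergence on measurable boxes $\{x_v\in A_v\text{ for }v\in P\}$, $P$ finite. By the Markov--Kakutani theorem, every non-empty closed convex shift-invariant set of couplings contains a shift-invariant coupling. The same theorem gives the following.

\begin{lemma}[Equivariant choices]\label{choice}
Let $\X$ be a $\Z^d$-system and $K$ a compact metrizable space. Let $x\mapsto\Omega_x$ be a measurable family of non-empty closed subsets of $K^{\Z^d}$ such that $\Omega_{T^vx}$ is the shift of $\Omega_x$ by $v$. Then on some extension of $\X$ there is a $K$-valued function $\xi$ with $(T^v\xi)_{v\in\Z^d}\in\Omega_x$ almost everywhere.
\end{lemma}

\begin{proof}
The measures on $X\times K^{\Z^d}$ with first marginal $\mu$ that are carried by $\{(x,\omega):\omega\in\Omega_x\}$ form a compact convex invariant set. It is non-empty by measurable selection, so it contains an invariant measure.
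\end{proof}

\subsection{Box seminorms}

To commuting measure-preserving transformations $U_1,\dots,U_s$ of $X$, Host \cite{H} associates a measure $\mu_{U_1,\dots,U_s}$ on $X^{\{0,1\}^s}$ with marginals $\mu$. For $s=0$ it is $\mu$. We use the following facts from \cite[Sections 2 and 4]{H}.

\begin{itemize}
\item[(B1)] The measure is invariant under the diagonal action of any transformation commuting with the $U_i$. It is also invariant under the \emph{side transformations} $S_i$, which apply $U_i$ to the coordinates $x_\omega$ with $\omega_i=0$ and fix the others.
\item[(B2)] For bounded $f_\omega$,
$$\int\bigotimes_\omega f_\omega\,d\mu_{U_1,\dots,U_s}=\lim_{N\to\infty}\frac1N\sum_{n<N}\int\bigotimes_{\eta\in\{0,1\}^{s-1}}(U_s^nf_{\eta0}\cdot f_{\eta1})\,d\mu_{U_1,\dots,U_{s-1}},$$
and the corresponding formula holds with any $U_i$ in place of $U_s$.
\item[(B3)] Let $s\geq1$ and let $\mathcal C$ denote complex conjugation. The formula $\nn f^{2^s}=\int\bigotimes_\omega\mathcal C^{|\omega|}f\,d\mu_{U_1,\dots,U_s}$ defines a seminorm $\nn\cdot=\nn\cdot_{U_1,\dots,U_s}$, and the integral in (B2) has modulus at most $\prod_\omega\nn{f_\omega}$. There is an invariant $\sigma$-algebra $\cZ$ such that $\nn f=0$ if and only if $\E(f|\cZ)=0$. The $\sigma$-algebra $\cZ$ of a factor is contained in that of the extension. For $s=1$ it consists of the $U_1$-invariant sets.
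\end{itemize}

If $F_i$ is $U_i$-invariant and $|F_i|\leq1$ for each $i$, then
\begin{equation}\label{cs}
\Big|\int f\,F_1\cdots F_s\,d\mu\Big|\leq\nn f_{U_1,\dots,U_s}.
\end{equation}
This follows by induction on $s$: remove $F_s$ by the Cauchy--Schwarz inequality and the mean ergodic theorem for $U_s$, then use H\"older's inequality and (B2).

For a tuple $\bv=(v_1,\dots,v_s)$ in $\Z^d$ and $U_i=T^{v_i}$, we write $\mu_\bv$, $\nn\cdot_\bv$ and $\cZ_\bv$.

\subsection{Compact extensions}

We need the following form of the structure theory of compact extensions.

\begin{theorem}\label{compact}
Let $\mathcal Y\subset\mathcal W$ be invariant $\sigma$-algebras of a $\Z^d$-system, and let $H=\langle v_1,\dots,v_s\rangle$. Suppose that, for each $i$, the space $L^2(\mathcal W)$ is orthogonal to every bounded $f$ with
\begin{equation}\label{wm}
\lim_{N\to\infty}\frac1N\sum_{n<N}\|\E(T^{nv_i}f\cdot\bar f\,|\,\mathcal Y)\|_2^2=0.
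\end{equation}
Then $L^2(\mathcal W)$ is generated, as a closed $L^\infty(\mathcal Y)$-module, by the components of $\mathcal W$-measurable square-integrable functions $F\colon X\to\C^N$, $N\geq1$, such that $T^uF=\sigma_uF$ for all $u\in H$. Here $\sigma$ is a $\mathcal Y$-measurable cocycle of $H$ with values in the unitary group $U(N)$.
\end{theorem}

Indeed, the hypothesis says that $\mathcal W$ is a compact extension of $\mathcal Y$ for each $T^{v_i}$. It is then a compact extension for $H$; see \cite[Section 2]{FK} or \cite[Chapter 6]{F}. The conclusion is the description of compact extensions by invariant modules of finite rank, written in orthonormal bases. For a treatment without ergodicity see \cite{J}.

\section{Specializations, and the dilation lemma}\label{spec-sec}

Fix an integer $q\geq1$, and let $\Lambda=\{1,1+q,1+2q,\dots\}$. This set is closed under multiplication. All the notions below depend on $q$.

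The \emph{Furstenberg coupling} $\mu^F$ of a $\Z^d$-system $\X$ is defined by
$$\int\prod_{v\in P}f_v(x_v)\,d\mu^F=\lim_{N\to\infty}\frac1N\sum_{n<N}\int\prod_{v\in P}T^{(1+qn)v}f_v\,d\mu$$
for finite $P$ and bounded $f_v$. The limit exists by Tao's convergence theorem \cite{T}. The measure $\mu^F$ is invariant under the shift, under the diagonal action of $T$, and under $\tau\colon(x_v)_v\mapsto(T^{qv}x_v)_v$. Note that
\begin{equation}\label{Vv}
V_v\coloneqq\tau T^{-qv}\quad\text{acts on the coordinate $x_w$ as }T^{q(w-v)};
\end{equation}
in particular it fixes $x_v$.

\begin{definition}[Specialization]
A finite family of sets $(A_v)_{v\in P}$ is \emph{rare} if $\mu^F(x_v\in A_v\text{ for all }v\in P)=0$. A coupling is \emph{admissible} if it gives measure zero to the box of every rare family.

A \emph{specialization} of $\X$ is a $\Z^d$-system $\X'=(X',\mu',T')$ with a measure-preserving map $\theta\colon X'\to X$ such that the law of $(\theta T'^vx')_{v\in\Z^d}$ is admissible. We regard functions on $X$ as functions on $X'$ through $\theta$.
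\end{definition}

The map $\theta$ is not required to be equivariant, so differences $\partial_vf$ in $\X'$ are taken with respect to the new action. The admissible couplings form a closed convex shift-invariant set. Every shift-invariant admissible coupling, for example $\mu^F$, is a specialization with $\theta=x_0$.

\begin{lemma}[Persistence]\label{persist}
Let $\X'$ be a specialization of $\X$.
\begin{itemize}
\item[(i)] Let $f$ take values in a compact metrizable space $K$, let $P$ be finite and let $C\subset K^P$ be closed. If $(T^{rv}f)_{v\in P}\in C$ almost everywhere for every $r\in\Lambda$, then $(T'^vf)_{v\in P}\in C$ almost everywhere.
\item[(ii)] Functions that are $L$-invariant, or rational, in $\X$ remain so in $\X'$.
\item[(iii)] A specialization of $\X'$ is a specialization of $\X$.
\end{itemize}
\end{lemma}

\begin{proof}
The complement of $C$ is a countable union of open boxes, and each of them gives a rare family. This proves (i), and (ii) is a special case. For (iii), let $(A_v)_{v\in P}$ be rare in $\X$ and let $r\in\Lambda$. The progression $r\Lambda$ has positive density in $\Lambda$, so the family that places $A_v$ at $rv$ is rare too. Hence $\mu'(\bigcap_vT'^{-rv}A_v)=0$ for every $r\in\Lambda$, and $(A_v)_{v\in P}$ is rare in $\X'$.
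\end{proof}

The proof of (i) applies equally to any admissible coupling, shift-invariant or not. We can now state the main technical result, which is proved in Sections \ref{tame-sec}--\ref{box-sec}.

\begin{theorem}[Rational specialization]\label{ergodic}
For every $d\geq0$ and $q\geq1$, every $\Z^d$-system $\X$ has a specialization in which all functions on $X$ are rational.
\end{theorem}

The link with tilings is the following.

\begin{lemma}[Dilation lemma {\cite[Lemma 3.1]{GT25}}]\label{dil}
Let $f,a,g\colon G\to\Z$ be finitely supported, bounded and periodic respectively, with $f*a=g$. If $q$ is sufficiently divisible, then
$$\sum_yf(y)a(x-ry)=g(x)$$
for all $x\in G$ and all $r\in\Lambda$.
\end{lemma}

For a tiling $\one_F*\one_A=1$ of $\Z^d$ one can take $q=|F|$; see \cite[Theorem 10]{Sz} or \cite[Section 3]{G}.

\begin{proof}[Proof of Theorems \ref{general} and \ref{main}, assuming Theorem \ref{ergodic}]
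Let $a$ solve \eqref{system}. Choose $q$ so that Lemma \ref{dil} applies to each equation and each $g_j$ is $qG$-periodic. Choose a surjection $p\colon\Z^n\to G$, and a preimage $\tilde y$ of each $y\in G$.

Let $X$ be the orbit closure of $(a,0)$ in $\Sigma^G\times G/qG$, equipped with an invariant probability measure, and let $\Z^n$ act through $p$. Define $\mathsf a(b,z)=b(0)$ and $\mathsf z(b,z)=z$. These functions are $\ker p$-invariant, and for all $r\in\Lambda$ and $v\in\Z^n$,
$$\sum_yf_j(y)\,T^{-r\tilde y}\mathsf a=g_j(\mathsf z),\qquad T^{rv}\mathsf z=\mathsf z+p(v).$$
Pass to a specialization in which $\mathsf a$ is rational. By Lemma \ref{persist}, the invariance and the identities with $r=1$ still hold. The $\ker p$-invariant factor is thus a $G$-system in which, for almost every $x$ with $\mathsf z(x)=0$, the function $a_x(v)=\mathsf a(T^vx)$ solves \eqref{system}. The event $\mathsf z=0$ has positive probability.

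Choose $\Sigma$-valued functions $\mathsf a_l$, each invariant under a subgroup of finite index in $G$, with $\mu(\mathsf a\neq\mathsf a_l)\leq2^{-l}$. By the pointwise ergodic theorem, for almost every $x$ the function $a_x$ differs from the periodic function $a_l(v)=\mathsf a_l(T^vx)$ on a set of some density $\delta_l$, where $\sum_l\delta_l<\infty$. Fix such an $x$ with $\mathsf z(x)=0$. Then $a_x$ is a limit-periodic solution.

Extend each $a_l$ continuously to $\overline G$. The set $\{a_l\neq a_{l+1}\}$ has measure at most $\delta_l+\delta_{l+1}$, so $a_l$ converges almost everywhere to some $\tilde a$. The set $\{f_j*a_l\neq g_j\}$ has measure at most $|\supp f_j|\,\delta_l$, so $\tilde a$ solves \eqref{system} almost everywhere. Approximating by $a_l$ shows that the average of $a_x(\cdot+h)a_x(\cdot)$ exists and equals
$$\int_{\overline G}\tilde a(\omega+h)\tilde a(\omega)\,d\omega=\sum_\chi|\widehat{\tilde a}(\chi)|^2\chi(h),$$
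where $\chi$ ranges over the characters of finite order. This proves Theorem \ref{general}.

For Theorem \ref{main}, take $\Sigma=\{0,1\}$ and $\one_W=\tilde a$. By the pointwise ergodic theorem on $\overline G$, for almost every $\omega$ the function $\tilde a(\omega+\cdot)$ differs from $a_l(\omega+\cdot)$ on a set whose density tends to zero as $l\to\infty$. So the same conclusions hold for it.
\end{proof}

\begin{proof}[Proof of Corollary \ref{padic}]
A measurable tiling restricts to a tiling on almost every coset of $\Z^d$, which gives one direction. Conversely, let $W$ be as in Theorem \ref{main}. Applying the dilation lemma on almost every coset, we see that the sets $W+ry$, $y\in F$, partition $\prod_p\Z_p^d$ for every positive $r=1\bmod|F|$. Choose such $r$ tending to $1$ in $\Z_p$ for $p$ dividing $|F|$, and to $0$ in $\Z_p$ for all other $p$. Translation is continuous in $L^1$, so $W$ tiles by translations of the first group of coordinates alone. By Fubini's theorem, almost every slice of $W$ is as required.
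\end{proof}

\begin{proof}[Proof of Corollary \ref{norot}]
The map $\omega\mapsto e(\Phi(\{v:\omega+v\in W\}))$ is a unimodular eigenfunction for the translation action of $G$ on $\overline G$, with eigenvalue $e(-\xi)$. All eigenvalues of this action have finite order.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ramsey}]
By the Furstenberg correspondence principle, there are a system and a set $A_0$ of positive measure such that $A$ contains a translate of every finite $Q$ with $\mu(\bigcap_{v\in Q}T^{-v}A_0)>0$. In a specialization where $A_0$ is rational, choose $m$ and an $m\Z^d$-invariant set $B$ with $\mu'(B\setminus A_0)<\varepsilon\mu'(B)$. Given $P$, averaging over $B$ gives $P'\subset P$ with $|P'|\geq(1-\varepsilon)|P|$ and $\mu'(\bigcap_{v\in P'}T'^{-mv}A_0)>0$. So the family that places $A_0$ at each point of $mP'$ is not rare, and we can take $Q=rmP'$ for some $r\in\Lambda$.
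\end{proof}

\section{Tame functions}\label{tame-sec}

Specializations can be transported along factor maps.

\begin{lemma}[Lifting]\label{lift}
Let $\pi\colon\X\to\Y$ be a factor map over $p\colon\Z^n\to\Z^d$.
\begin{itemize}
\item[(i)] If $(\X',\theta)$ is a specialization of $\X$, then the factor of $\X'$ generated by $\pi\theta$ is a $\Z^d$-system and is a specialization of $\Y$.
\item[(ii)] If $(\Y',\theta_Y)$ is a specialization of $\Y$, then there are a specialization $(\X',\theta_X)$ of $\X$ and a factor map $\pi'\colon\X'\to\Y'$ over $p$ with $\theta_Y\pi'=\pi\theta_X$.
\end{itemize}
\end{lemma}

\begin{proof}
In (i), $\ker p$ acts trivially on the factor by Lemma \ref{persist}(ii), and rare families of $\Y$ lift to rare families of $\X$.

For (ii), view $\Y=(Y,\nu,T)$ and $\Y'$ as $\Z^n$-systems. Then $\Y'$ is still a specialization of $\Y$, as one sees by intersecting sets whose indices have the same image under $p$. Let $\lambda_Y$ be the corresponding coupling on $Y^{\Z^n}$.

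Take a finite set $P\subset\Z^n$ and a finite partition of $Y$. On each box $C\subset Y^P$ formed from cells of the partition, put $D=\lambda_Y(C)/\nu^F(C)$, with $0/0=0$. Since $\lambda_Y$ is admissible, $D\mu^F$ is a probability measure on $X^{\Z^n}$. It vanishes on the boxes of rare families and agrees with $\lambda_Y$ on the boxes $C$. Since $\Y$ is a factor and $D$ depends only on the coordinates $y_w=\pi(x_w)$, for $A\subset X$ and $v\in P$ we have
$$\int\one_A(x_v)\,D\,d\mu^F=\int\E(\one_A|Y)(y_v)\,D\,d\nu^F.$$
This is within $\varepsilon$ of $\mu(A)$ as soon as $\E(\one_A|Y)$ varies by at most $\varepsilon$ on each cell.

Let $P$ grow and the partition become finer along an ultrafilter. The limit is a finitely additive probability on the algebra generated by boxes, with all marginals equal to $\mu$. It is countably additive, because each box can be approximated from inside by compact boxes. So there is an admissible coupling of $\mu$ that projects to $\lambda_Y$. The set of all such couplings is closed, convex and shift-invariant, so it contains a shift-invariant $\lambda$. Let $\X'$ be the relatively independent joining of $(X^{\Z^n},\lambda)$ and $\Y'$ over $(Y^{\Z^n},\lambda_Y)$.
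\end{proof}

\begin{definition}[Tameness]
A set $A\subset X$ is \emph{tame} if every specialization of $\X$ has a further specialization in which $A$ is rational. We write $\cT$ for the collection of tame sets, and call a function \emph{tame} if it is $\cT$-measurable.
\end{definition}

\begin{proposition}[Properties of tameness]\label{tame}\leavevmode
\begin{itemize}
\item[(i)] Rational sets are tame. Tame sets remain tame in every specialization. If every specialization has a further specialization in which $A$ is tame, then $A$ is tame.
\item[(ii)] $\cT$ is an invariant $\sigma$-algebra. Every specialization has a further specialization in which all sets of $\cT$ are rational.
\item[(iii)] Let $\X\to\Y$ be a factor map over some $p$. A function on $Y$ is tame in $\Y$ if and only if it is tame in $\X$.
\item[(iv)] In the setting of (iii), if $f$ is bounded and tame in $\X$, then $\E(f|Y)$ is tame.
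\end{itemize}
\end{proposition}

\begin{proof}
Part (i) follows from Lemma \ref{persist}.

Let $A_1,A_2,\dots$ be tame, and let $\X'$ be a specialization. Choose successive specializations $\X_1,\X_2,\dots$ of $\X'$ with $A_l$ rational in $\X_l$. Each gives a shift-invariant admissible coupling of $\mu'$; let $\lambda$ be a limit point of these couplings. Given $l$ and $\varepsilon$, the set $A_l$ is within $\varepsilon$ of an $m\Z^d$-invariant set of $\X_l$ for some $m$. That set stays invariant in all later $\X_{l'}$. So $A_l\triangle T^{-mv}A_l$ has measure at most $2\varepsilon$ in $\X_{l'}$, for all $v$ and all $l'\geq l$. This bound passes to $\lambda$. By \eqref{rat}, all the $A_l$ are rational for $\lambda$, and hence so is every set in the $\sigma$-algebra that they generate. Since $\cT$ is separable, this proves (ii) except for the invariance.

For (iii), let $A$ be tame in $\Y$ and let $\X'$ be a specialization of $\X$. Lemma \ref{lift}(i) gives a factor $\Y'$ of $\X'$ that specializes $\Y$. Specialize $\Y'$ to make $A$ rational, and lift this along $\X'\to\Y'$ by Lemma \ref{lift}(ii). Thus $A$ is tame in $\X$. Conversely, let $A$ be tame in $\X$ and let $\Y'$ be a specialization of $\Y$. Lift it to $\X'$, specialize $\X'$ to make $A$ rational, and apply Lemma \ref{lift}(i) to $\X'\to\Y'$. By \eqref{rat}, $A$ is rational in the resulting specialization of $\Y'$. Applying (iii) to the automorphisms $T^u$ gives the invariance of $\cT$.

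For (iv), form the relatively independent joining of countably many copies of $\X$ over $\Y$. Each copy of $f$ is tame there by (iii), and the averages of these copies converge to $\E(f|Y)$. Apply (ii) and (iii).
\end{proof}

By (ii), a function of countably many tame functions is tame, and so is a limit in measure of tame functions. We will use these facts, and part (iii), without further comment.

\section{Correcting approximate solutions of difference equations}\label{stab-sec}

In this section $|t|$ denotes one of two norms on $\T$: the \emph{usual} distance from $t$ to $0$, or the \emph{discrete} norm $\one_{t\neq0}$. Given commuting measure-preserving transformations $S_1,\dots,S_s$ and $\bh\in\Z^s$, we write
$$S^\bh=S_1^{h_1}\cdots S_s^{h_s},\qquad\Delta_\bh=\prod_{i=1}^s(1-S_i^{h_i}).$$
For $\omega\in\{0,1\}^s$ we put $\omega\bh=(\omega_ih_i)_i$. Multiplying the identities $1-S_i^{h_i}=(1-S_i^{g_i})-S_i^{h_i}(1-S_i^{g_i-h_i})$ gives
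\begin{equation}\label{subdiv}
\Delta_\bh=\sum_{\omega\in\{0,1\}^s}(-1)^{|\omega|}S^{\omega\bh}\Delta_{\bg-\omega\bh}\qquad\text{for all }\bg,\bh\in\Z^s.
\end{equation}

\subsection{A stability lemma}

\begin{lemma}[Stability]\label{stab}
For every $s\geq0$ and $\varepsilon>0$ there is $\delta>0$ with the following property, for either norm. If $k\colon X\to\T$ satisfies $\int|\Delta_\bh k|\leq\delta$ for all $\bh\in\Z^s$, then there is $k'\colon X\to\T$ with $\int|k-k'|\leq\varepsilon$ and $\Delta_\bh k'=0$ for all $\bh$.
\end{lemma}

\begin{proof}
By a \emph{mean} over $\bh$ we understand the weak limit in $L^2$, along a fixed non-principal ultrafilter, of the averages over $\bh\in\{1,\dots,N\}^s$. Let $\rho_k$ be the mean of $|\Delta_\bh k|$. Then $\int\rho_k\leq\delta$. Taking the mean over $\bg$ in \eqref{subdiv} gives
\begin{equation}\label{control}
|\Delta_\bh k|\leq\sum_\omega S^{\omega\bh}\rho_k\qquad\text{for all }\bh.
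\end{equation}
For $I\subset\{1,\dots,s\}$, let $\E_I$ be the conditional expectation onto the sets invariant under all $S_i$, $i\in I$. Thus $\E_I\E_{I'}=\E_{I\cup I'}$, and the mean of $S^{\omega\bh}f$ is $\E_{\supp\omega}f$. We will make the functions $\E_I\rho_k$ uniformly small one at a time, in order of decreasing $|I|$.

\smallskip
\emph{The inductive step.} Let $\mathcal U$ be the family of sets already treated and let $I$ be the next set. So $\mathcal U$ contains all proper supersets of $I$, and no subset of $I$. Write $\rho=\rho_k$, and suppose that $\int\rho\leq\eta\leq1$ and that $\E_{I'}\rho\leq\eta$ for all $I'\in\mathcal U$. We construct $k'$ with
\begin{equation}\label{step}
\mu(k\neq k')\leq\sqrt\eta,\qquad\E_{I'}\rho_{k'}\leq C_s\sqrt\eta\quad\text{for all }I'\in\mathcal U\cup\{I\}.
\end{equation}

Let $B=\{\E_I\rho>\sqrt\eta\}$, so that $\mu(B)\leq\sqrt\eta$. If $I'\not\subset I$ then $I\cup I'\in\mathcal U$, and so
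\begin{equation}\label{sparse}
\E_{I'}\E_I\rho\leq\eta,\qquad\E_{I'}\one_B=\E_{I\cup I'}\one_B\leq\sqrt\eta.
\end{equation}
Let $J$ be the complement of $I$. We write $\Delta^I$ and $\Delta^J$ for the partial products of $\Delta$, and $\zeta$ for a non-zero element of $\{0,1\}^J$. By \eqref{sparse}, the averages over $\bg\in\{1,\dots,N\}^J$ of $\sum_\zeta S^{\zeta\bg}\E_I\rho$ converge in $L^2$ to a function bounded by $(2^s-1)\eta$. So for almost every $x$ there is $\bg\in\Z^J$ with
\begin{equation}\label{goodg}
\sum_\zeta(S^{\zeta\bg}\E_I\rho)(x)\leq2^s\eta.
\end{equation}
Let $\bg(x)$ be the first such $\bg$ in a fixed enumeration. Both $B$ and $\bg(\cdot)$ are invariant under $S_i$ for $i\in I$. Define
$$k'(x)=k(x)-\one_B(x)\,(\Delta^J_{\bg(x)}k)(x).$$
Then $|\Delta_\bh k'|\leq|\Delta_\bh k|+\sum_\omega S^{\omega\bh}\one_B$. With \eqref{sparse}, this proves \eqref{step} for $I'\in\mathcal U$.

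It remains to bound $\E_I\rho_{k'}$. Call $(x,\bh)$ \emph{exceptional} if $S^{\omega\bh}x\in B$ for some $\omega$ with $\supp\omega\not\subset I$. By \eqref{sparse}, the exceptional pairs contribute at most $2^s\sqrt\eta$ to $\rho_{k'}$. Suppose that $(x,\bh)$ is not exceptional. If $x\notin B$, then $\Delta_\bh k'(x)=\Delta_\bh k(x)$, and this case contributes at most $\one_{X\setminus B}\E_I\rho\leq\sqrt\eta$ to $\E_I\rho_{k'}$. If $x\in B$ and $\bg=\bg(x)$, then \eqref{subdiv} in the directions $J$ gives, at the point $x$,
$$\Delta_\bh k'=\Delta^I_\bh(\Delta^J_\bh-\Delta^J_\bg)k=\sum_\zeta(-1)^{|\zeta|}S^{\zeta\bh}\Delta^I_\bh\Delta^J_{\bg-\zeta\bh}k.$$
By \eqref{control}, the norm of this is at most a sum of at most $4^s$ terms $\rho(S^{\mathbf a}x)$. In each term $a_i\in\{0,h_i\}$ for $i\in I$ and $a_j\in\{0,h_j,g_j\}$ for $j\in J$, and one of the options $h_j,g_j$ is taken for at least one $j\in J$.

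Work on a level set of $\bg(\cdot)$, take the mean over $\bh$, and apply $\E_I$. A term that uses some $h_j$ with $j\in J$ gives at most $\eta$, by \eqref{sparse}. Every other term gives some $S^{\zeta\bg}\E_I\rho$, which is at most $2^s\eta$ by \eqref{goodg}. This proves \eqref{step}. Note that \eqref{step} also gives $\int\rho_{k'}\leq C_s\sqrt\eta$, so the step can be repeated.

\smallskip
\emph{Conclusion.} After $2^s$ steps we have treated $I=\emptyset$. So, after changing $k$ on a set of small measure, $\rho_k$ is uniformly small. By \eqref{control}, $|\Delta_\bh k|\leq\eta'$ almost everywhere for all $\bh$, where $\eta'\to0$ as $\delta\to0$.

For the discrete norm this means $\Delta_\bh k=0$. For the usual norm, lift $\Delta_\bh k$ to a real function $\sigma_\bh$ bounded by $\eta'$. If $(2^s+1)\eta'<1$, then \eqref{subdiv} lifts to the real identity $\sigma_\bh=\sum_\omega(-1)^{|\omega|}S^{\omega\bh}\sigma_{\bg-\omega\bh}$. Taking the mean over $\bg$ gives $\sigma_\bh=\Delta_\bh\sigma$, where $\sigma$ is the mean of $\sigma_\bg$ and is bounded by $\eta'$. So $k-\sigma$ is an exact solution.
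\end{proof}

\subsection{The system of cubes}\label{cube-sec}

Let $\X$ be a $\Z^d$-system and $\bv=(v_1,\dots,v_s)$ a tuple in $\Z^d$. The \emph{system of cubes} $\X^\bv$ is the space $X^{\{0,1\}^s}$ with the measure $\mu_\bv$ and the action of $\Z^d\times\Z^s$ in which $(u,\bh)$ acts as $T^uS^\bh$. Here $T$ acts diagonally and the $S_i$ are the side transformations. Each coordinate $x_\omega$ is a factor map to $\X$ over the surjection $(u,\bh)\mapsto u+\sum_{i:\omega_i=0}h_iv_i$. So tame functions of any $x_\omega$ are tame in $\X^\bv$.

We identify $\X$ with the coordinate $x_0$, which is a factor over
$$p(u,\bh)=u+\sum_ih_iv_i.$$
For $k\colon X\to\T$ put $\square k=\sum_\omega(-1)^{|\omega|}k(x_\omega)$. Every coordinate other than $x_0$ is fixed by some $S_i$, so
\begin{equation}\label{cubeid}
\Delta_\bh(\square k)=\Delta_\bh k\qquad\text{for all }\bh\in\Z^s.
\end{equation}
Regard $k$ and $\square k$ as two functions on $\X^\bv$. By Lemma \ref{persist}, the identity \eqref{cubeid} and the $\ker p$-invariance of $k$ hold in every specialization of $\X^\bv$. This is the setting for the next proposition.

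\begin{proposition}[From a rational right-hand side to an exact solution]\label{exact}
Let $\W$ be a $\Z^d\times\Z^s$-system, and let $L$ be a subgroup containing $\ker p$. Let $R$ be a rational set. Let $\kappa,\beta$ be $\T$-valued functions such that $\kappa$ is $L$-invariant and $\Delta_\bh\beta=\Delta_\bh\kappa$ for all $\bh$. Suppose that one of the following holds:
\begin{itemize}
\item[(a)] the norm is the usual one, $s\geq1$, and $\one_R\beta$ is rational;
\item[(b)] the norm is discrete, and $\one_R\beta=0$.
\end{itemize}
Then for every $\varepsilon>0$ there are $m\geq1$ and an $L$-invariant function $\kappa'$ with
$$\partial_{mv_1}\cdots\partial_{mv_s}\kappa'=0,\qquad\int_R|\kappa-\kappa'|\leq\varepsilon.$$
\end{proposition}

\begin{proof}
Let $\delta$ be small. Choose $m$, and an $m\Z^{d+s}$-invariant set $R_0$ and function $\beta_0$, such that $\mu(R\triangle R_0)\leq\delta$ and $\int|\one_R\beta-\beta_0|\leq\delta$. In case (b) take $\beta_0=0$. Then $\Delta_{m\bh}\beta_0=0$, so for all $\bh$,
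$$\int_{R_0}|\Delta_{m\bh}\kappa|=\int_{R_0}|\Delta_{m\bh}(\beta-\beta_0)|\leq2^{s+1}\delta.$$
The set $R_1=\{\E(\one_{R_0}|\cI(L))>\sqrt\delta\}$ is invariant under both $L$ and $m\Z^{d+s}$, and $\mu(R_0\setminus R_1)\leq\sqrt\delta$. Since $\Delta_{m\bh}\kappa$ is $L$-invariant,
$$\int|\Delta_{m\bh}(\one_{R_1}\kappa)|=\int_{R_1}|\Delta_{m\bh}\kappa|\leq2^{s+1}\sqrt\delta.$$
Apply Lemma \ref{stab} to $\one_{R_1}\kappa$ and the transformations $S_i^m$, inside the factor $\cI(L)$. On this factor $S_i$ acts as $T^{v_i}$, so the resulting function $\kappa'$ is as required.
\end{proof}

We will return from cubes to $\X$ as follows. For $R\subset X^{\{0,1\}^s}$, define its \emph{shadow} to be the set $E_R=\{\E(\one_R|x_0)>0\}\subset X$. Almost every point of $R$ has $x_0\in E_R$. Applying Proposition \ref{tame}(iv) to $\one_R$ and $\one_Re(k)$, we find:
\begin{equation}\label{shadow}
\text{if $R$ and $\one_Rk$ are tame in $\X^\bv$, then $E_R$ and $\one_{E_R}k$ are tame in $\X$.}
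\end{equation}

\section{Rational specialization, I: polynomials}\label{poly-sec}

We now prove, by induction on $d$, that all functions on all $\Z^d$-systems are tame. By Proposition \ref{tame}(ii), this implies Theorem \ref{ergodic}. The case $d=0$ is trivial. For the rest of the paper we fix $d\geq1$ and assume the claim in all smaller dimensions.

\begin{lemma}[Functions of fewer variables]\label{lower}
A function $f$ on a $\Z^n$-system that is invariant under a subgroup $L$ with $n-\rank L<d$ is tame.
\end{lemma}

\begin{proof}
Call $L$ \emph{saturated} if $\Z^n/L$ is torsion-free. In that case $\cI(L)$ is a factor over $\Z^n\to\Z^n/L$, and the induction hypothesis applies.

In general, let $L'\supset L$ be the saturated subgroup of the same rank, and choose $m$ with $mL'\subset L$. Extend the system by a coordinate $z\in(\Z/m\Z)^n$ on which $\Z^n$ acts by translation. For $c\in(\Z/m\Z)^n$, put $f_c(x,z)=f(T^ux)$ if $z+u=c$ for some $u\in L'$, and let $f_c$ be a fixed constant otherwise. This is well defined and $L'$-invariant, hence tame. As $z$ is rational and $f=f_z$, the function $f$ is tame.
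\end{proof}

\begin{definition}[Polynomials]
Let $b_1,\dots,b_h$ be a basis of a saturated subgroup $H\leq\Z^d$, and let $\alpha\in\Z_{\geq0}^h$. A $\T$-valued function $k$, on a $\Z^d$-system or on $\Z^d$ itself, is a \emph{polynomial of type $(b,\alpha)$} if $\partial_{b_i}^{\alpha_i+1}k=0$ for all $i$. We call $h$ the \emph{rank} and $|\alpha|=\sum_i\alpha_i$ the \emph{degree} of the type.
\end{definition}

We identify $H$ with $\Z^h$, and write $\partial^\gamma=\prod_i\partial_{b_i}^{\gamma_i}$. A polynomial of type $(b,\alpha)$ satisfies
$$T^uk=\sum_{\gamma\leq\alpha}\binom u\gamma\partial^\gamma k\qquad(u\in H).$$
Its \emph{top coefficient} $\partial^\alpha k$ is $H$-invariant, and it is multiplied by $r^{|\alpha|}$ if each $b_i$ is replaced by $rb_i$. By Lemma \ref{persist}, $k$ keeps its type in every specialization, although its top coefficient may change. For $h=0$ every function is a polynomial, and is its own top coefficient.

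\begin{proposition}\label{poly}
On a $\Z^d$-system, every polynomial of positive rank is tame.
\end{proposition}

The proof has an algebraic part and an equidistribution part.

\subsection{Splitting exact solutions}

\begin{lemma}[Splitting]\label{split}
Let $k$ be a polynomial of type $(b,\alpha)$ and rank $h$, where either $h=0$ or $|\alpha|\geq1$. Suppose that
\begin{equation}\label{pde}
m^{|\alpha|}\,\partial_{mv_1}\cdots\partial_{mv_s}\partial^\alpha k=0
\end{equation}
for some $m\geq1$, $s\geq0$ and $v_1,\dots,v_s\notin H$. Then, on some extension, $k$ is a function of a rational function and of finitely many polynomials. Each of these polynomials either has rank $h+1$, or (only if $h\geq1$) has rank $h$ and degree $|\alpha|-1$.
\end{lemma}

\begin{proof}
The equation \eqref{pde} survives if $m$ is replaced by a multiple, or if $v_l$ is changed by an element of $H$. So we may assume that each subgroup $H+\Z v_l$ is saturated.

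First let $k$ be a function on $\Z^d$, and let $m=1$. The Noetherian ring $\Z[\Z^d]$ acts on $\T^{\Z^d}$, which is its Pontryagin dual. Write $\mathfrak a^\perp$ for the functions annihilated by an ideal $\mathfrak a$. By duality, $(\mathfrak a\cap\mathfrak b)^\perp=\mathfrak a^\perp+\mathfrak b^\perp$. Put
$$\mathfrak a=(\partial_{b_1}^{\alpha_1+1},\dots,\partial_{b_h}^{\alpha_h+1},\partial^\alpha),\qquad\mathfrak b_l=(\partial_{b_1},\dots,\partial_{b_h},\partial_{v_l}).$$
By hypothesis, the product $\mathfrak a\mathfrak b_1\cdots\mathfrak b_s$ annihilates $k$. The Artin--Rees lemma gives $\mathfrak c\cap\mathfrak b^N\subset\mathfrak c\mathfrak b$ for any two ideals and all large $N$. Using this $s$ times, we find $N$, independent of $k$, such that
$$\mathfrak a\cap\mathfrak b_1^N\cap\dots\cap\mathfrak b_s^N\subset\mathfrak a\mathfrak b_1\cdots\mathfrak b_s.$$
Hence $k\in\mathfrak a^\perp+\sum_l(\mathfrak b_l^N)^\perp$. The elements of $(\mathfrak b_l^N)^\perp$ are polynomials of a fixed type of rank $h+1$. If $h=0$ then $\mathfrak a^\perp=0$. If $h\geq1$, an element of $\mathfrak a^\perp$ is, on each coset of $H$, a combination of the $\binom u\gamma$ with $\gamma\leq\alpha$ and $\gamma\neq\alpha$. It is therefore a sum of polynomials of the types obtained by lowering one $\alpha_i$ by one. So $k$ is a sum of polynomials with types from a fixed finite list, all of the permitted kinds.

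For general $m$, apply this to $u\mapsto k(c+mu)$ for each residue class $c+m\Z^d$. Each summand, viewed as a function on $c+m\Z^d$, extends to a polynomial of the same type on $\Z^d$. Indeed, on each coset of the relevant saturated subgroup one can lift the coefficients to $\R$ and use the resulting real polynomial. We obtain polynomials $k_{c,j}$ on $\Z^d$, of the listed types, with $k(v)=\sum_jk_{v\bmod m,j}(v)$.

Finally let $k$ be a function on a system. Extend the system by a coordinate $z\in(\Z/m\Z)^d$. Let $\Omega_{(x,z)}$ be the set of families $(k_{c,j})$ of polynomials on $\Z^d$ of the listed types such that $k(T^vx)=\sum_jk_{z+v,j}(v)$ for all $v$. These sets are non-empty, closed and equivariant. By Lemma \ref{choice}, on a further extension we have $k=\sum_jk_{z,j}$ with each $k_{c,j}$ of the required type.
\end{proof}

\subsection{The structured part of a polynomial}

We prove Proposition \ref{poly} by downward induction on the rank, and for fixed rank by induction on the degree. Degree zero is covered by Lemma \ref{lower}. So let $k$ have type $(b,\alpha)$, rank $h\geq1$ and degree $j\geq1$, and let $\kappa=\partial^\alpha k$. By the induction hypothesis and Lemma \ref{split},
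\begin{equation}\label{known}
\text{every polynomial of type $(b,\alpha)$ that satisfies \eqref{pde} is tame.}
\end{equation}

For $n\geq1$, $s\geq0$ and $\bv\in(\Z^d\setminus H)^s$, consider the set of cubes
$$R_{n,\bv}=\{n\square\kappa=0\}\subset X^{\{0,1\}^s}.$$
Let $E\subset X$ be the union of the shadows of these countably many sets. Like $\kappa$, the set $E$ is $H$-invariant. By construction, for every such $\bv$,
\begin{equation}\label{nontorsion}
\square\kappa\text{ has infinite order at $\mu_\bv$-almost every cube with }x_0\notin E.
\end{equation}

\begin{lemma}\label{structured}
The function $\one_Ek$ is tame.
\end{lemma}

\begin{proof}
Fix $R=R_{n,\bv}$. Since $\kappa$ is tame by Lemma \ref{lower}, $R$ is tame in $\X^\bv$. By \eqref{shadow}, it suffices to show that $\one_Rk$ is tame in $\X^\bv$. Any specialization of $\X^\bv$ has a further specialization $\W$ in which $R$ is rational. By Proposition \ref{tame}(i), it is enough to show that $\one_Rk$ is tame in $\W$.

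In $\X^\bv$ we have, for every $r\in\Lambda$,
$$n\,\partial_{rb_1}^{\alpha_1}\cdots\partial_{rb_h}^{\alpha_h}\square k=r^jn\square\kappa=0\quad\text{on }R.$$
Define $\kappa_\W=n\partial^\alpha k$ and $\beta=n\partial^\alpha\square k$, now using the action of $\W$. By Lemma \ref{persist}(i), $\beta$ vanishes on $R$. The function $\kappa_\W$ is invariant under $L=\ker p+H$, and \eqref{cubeid} gives $\Delta_\bh\beta=\Delta_\bh\kappa_\W$.

Given $\varepsilon>0$, Proposition \ref{exact}(b) provides $m$ and an $L$-invariant $\kappa'$ with $\partial_{mv_1}\cdots\partial_{mv_s}\kappa'=0$, such that the set $C=\{\kappa'=\kappa_\W\}$ satisfies $\mu(R\setminus C)\leq\varepsilon$. The objects $k,\kappa',C$ all live on the factor $\cI(\ker p)$, which is a $\Z^d$-system. There $\kappa'$ and $C$ are $H$-invariant.

On some extension of this $\Z^d$-system there is a polynomial $k'$ of type $(b,\alpha)$ with $n\partial^\alpha k'=\kappa'$, and with $k'=k$ on $C$. This follows from Lemma \ref{choice}, since the requirements can be met on each coset of $H$ separately. The polynomial $k'$ satisfies \eqref{pde} with $nm$ in place of $m$, so it is tame by \eqref{known}. The set $C$ is tame by Lemma \ref{lower}. Hence $\one_{R\cap C}k$ is tame in $\W$. Now let $\varepsilon\to0$.
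\end{proof}

\subsection{The equidistributed part of a polynomial}

Write $\phi=\one_{X\setminus E}$. We show that, outside $E$, the non-constant coefficients of $k$ along a coset of $H$ are equidistributed under $\mu^F$.

\begin{lemma}\label{equi}
Let $f\colon H\to\Z$ be finitely supported, with $\sum_uf(u)=0$ and $\sum_uf(u)\binom u\gamma\neq0$ for some $\gamma\leq\alpha$. Define a function on $X^{\Z^d}$ by
$$\Psi=\phi(x_0)\,e\Big(\sum_{u\in H}f(u)k(x_u)\Big).$$
Then $\int\Psi\cdot g(x_{u_*})\prod_{v\in P}g_v(x_v)\,d\mu^F=0$ for every $u_*\in H$, every finite $P\subset\Z^d\setminus H$, and all bounded functions $g,g_v$.
\end{lemma}

\begin{proof}
Consider the homogeneous real polynomial of degree $j$ on $\R^h\times\R$ given by
$$Q(y,t)=\sum_uf(u)\frac{(y+qtu)^\alpha}{\alpha!}.$$
It is not identically zero, because some moment $\sum_uf(u)u^\gamma$ with $\gamma\leq\alpha$ is non-zero. On the other hand $Q(y,0)=0$. So $Q$ is not constant in the direction $(y_1,t_1)\coloneqq(-qu_*,1)$. We can therefore choose $(y_2,t_2),\dots,(y_j,t_j)\in H\times\Z$ such that the constant
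$$M=\partial_{(y_1,t_1)}\cdots\partial_{(y_j,t_j)}Q$$
is non-zero. It is an integer, since $y^\alpha/\alpha!$ and $\binom y\alpha$ have the same $j$-fold differences.

Let $U_i=T^{y_i}\tau^{t_i}$. This transformation moves $x_u$ by $y_i+qt_iu$. In particular $U_1$ fixes $x_{u_*}$, and every $U_i$ preserves $\phi(x_0)$. Almost surely $\kappa(x_u)=\kappa(x_0)$ for all $u\in H$. Hence, for all integers $n_1,\dots,n_j$,
$$(U_1^{n_1}-1)\cdots(U_j^{n_j}-1)\sum_uf(u)k(x_u)=Mn_1\cdots n_j\,\kappa(x_0).$$

By \eqref{cs} and \eqref{Vv}, it suffices to show that the box seminorm of $\Psi$ for the transformations $U_1,\dots,U_j$ and $(V_v)_{v\in P}$ vanishes. Apply (B2) to $U_1,\dots,U_j$, and recall that $V_v$ acts on $x_0$ as $T^{-qv}$. With $\bv=(-qv)_{v\in P}$, the relevant power of the seminorm is the iterated Ces\`aro limit, in $n_1,\dots,n_j\geq1$, of
$$\int\prod_\omega\phi(x_\omega)\cdot e(Mn_1\cdots n_j\,\square\kappa)\,d\mu_\bv.$$
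By \eqref{nontorsion} and dominated convergence, the innermost limit is already zero.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{poly}]
Write $\Z^d=H\oplus H'$, and let $K$ be the torus $\T^{\{\gamma\,:\,0\neq\gamma\leq\alpha\}}$. For $w\in H'$, let $k_w\colon X^{\Z^d}\to K$ list the differences $\partial^\gamma$ at $u=0$ of the function $u\mapsto k(x_{w+u})$ on $H$. Put $\phi_w=\phi(x_w)$. Under an admissible coupling, this function of $u$ is almost surely a polynomial of multidegree at most $\alpha$. So it is constant precisely when $k_w=0$.

Lemma \ref{equi} and the shift-invariance of $\mu^F$ give the following. If $\chi$ is a non-trivial character of $K$, then $\phi_w\chi(k_w)$ is orthogonal, under $\mu^F$, to the product of any bounded function of a single coordinate with any product of bounded functions of single coordinates outside $w+H$.

Let $\psi$ be a Fej\'er kernel on $K$, let $P'\subset H'$ be finite, and set
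$$D=\prod_{w\in P'}\big(1+\phi_w(\psi(k_w)-1)\big)\geq0.$$
Expand $\psi-1$ into non-trivial characters. The orthogonality shows that $\int g(x_v)D\,d\mu^F=\int g\,d\mu$ for every $v$ and every bounded $g$. So $D\mu^F$ is an admissible coupling. The same expansion gives
$$\int\phi_w\,\eta(k_w)\,D\,d\mu^F=\mu(X\setminus E)\int_K\eta\psi$$
for $w\in P'$ and every trigonometric polynomial $\eta$, hence for every continuous $\eta$.

Let $P'$ increase to $H'$, and let $\psi$ concentrate at the origin. A limit point is an admissible coupling in which $k$ is almost surely constant on every coset of $H$ whose points lie outside $E$. The admissible couplings with this property form a closed convex shift-invariant set, so one of them is shift-invariant.

In this specialization $\phi k$ is $H$-invariant, hence tame, and $\one_Ek$ is still tame by Lemma \ref{structured}. So $k$ is rational in some further specialization. Finally, $k$ has the same type in every specialization of $\X$, so the whole argument can be started from any of them. Therefore $k$ is tame.
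\end{proof}

Combining Proposition \ref{poly} with the case $h=0$ of Lemma \ref{split}, we obtain:

\begin{corollary}\label{solutions}
On a $\Z^d$-system, every $\T$-valued function $k$ satisfying $\partial_{mv_1}\cdots\partial_{mv_s}k=0$, with $m\geq1$ and all $v_i$ non-zero, is tame.
\end{corollary}

\section{Rational specialization, II: box factors}\label{box-sec}

In this section $\bv=(v_1,\dots,v_s)$ is a tuple of $s\geq1$ non-zero vectors in $\Z^d$, and $H=\langle v_1,\dots,v_s\rangle$.

\begin{proposition}\label{box}
On every $\Z^d$-system, $\cZ_\bv\subset\cT$.
\end{proposition}

\subsection{Functions with tame derivatives}

\begin{lemma}\label{circle}
Let $k\colon X\to\T$ be such that $\partial_uk$ is tame for all $u\in H$. Then there is a tame set $E$ such that $\one_Ek$ is tame, and $\nn{\psi\one_{X\setminus E}e(k)}_\bv=0$ for every bounded tame $\psi$.
\end{lemma}

\begin{proof}
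On $\X^\bv$, let $B$ be the conditional expectation of $e(\square k)$ onto the tame $\sigma$-algebra of $\X^\bv$. Let $R=\{B\neq0\}$, a tame set, and let $E$ be its shadow.

An element of $H\times\Z^s$ moves each coordinate $x_\omega$ by an element of $H$. It therefore multiplies $e(\square k)$ by a tame unimodular function, and it multiplies $B$ by the same function. So $e(\square k)\overline B$ is invariant under $H\times\Z^s$. This subgroup has corank $d-\rank H<d$, so $e(\square k)\overline B$ is tame by Lemma \ref{lower}. It follows that $\one_R\square k$ is tame.

Any specialization of $\X^\bv$ has a further specialization $\W$ in which $R$ and $\one_R\square k$ are rational. Apply Proposition \ref{exact}(a) in $\W$, with $\kappa=k$, $\beta=\square k$ and $L=\ker p$. The functions $\kappa'$ that it provides live on the $\Z^d$-system $\cI(\ker p)$, so they are tame by Corollary \ref{solutions}. Letting $\varepsilon\to0$, we see that $\one_Rk$ is tame in $\W$. Hence it is tame in $\X^\bv$. By \eqref{shadow}, $E$ and $\one_Ek$ are tame.

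Finally, for bounded tame $\psi$,
$$\nn{\psi\one_{X\setminus E}e(k)}_\bv^{2^s}=\int\prod_\omega\mathcal C^{|\omega|}(\psi\one_{X\setminus E})(x_\omega)\cdot B\,d\mu_\bv=0,$$
because $B$ vanishes almost everywhere on $\{x_0\notin E\}$.
\end{proof}

\subsection{Reduction to the Abelian case}

\begin{proof}[Proof of Proposition \ref{box}]
We induct on $s$. The case $s=1$ is Lemma \ref{lower}. Let $s\geq2$, and let $\bv^i$ denote $\bv$ with $v_i$ removed. By the induction hypothesis, on every $\Z^d$-system and for bounded $f$,
\begin{equation}\label{lowerbox}
\E(f|\cT)=0\quad\Longrightarrow\quad\nn f_{\bv^i}=0\text{ for all }i.
\end{equation}
We will use the following remark twice:
\begin{equation}\label{orth}
\text{if }\nn{\psi f}_\bv=0\text{ for all bounded tame }\psi,\text{ then }f\perp L^2(\cZ_\bv\vee\cT).
\end{equation}

\emph{Step 1: modules of finite rank.} Suppose that $f$ satisfies \eqref{wm} for some $i$, with $\mathcal Y=\cT$. By (B2) and \eqref{lowerbox},
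$$\nn f_\bv^{2^s}=\lim_{N\to\infty}\frac1N\sum_{n<N}\nn{\E(T^{nv_i}f\cdot\bar f\,|\,\cT)}_{\bv^i}^{2^{s-1}}=0.$$
The same applies to $\psi f$ for bounded tame $\psi$. By \eqref{orth}, Theorem \ref{compact} applies to $\mathcal W=\cZ_\bv\vee\cT$. So it suffices to prove that $F\colon X\to\C^N$ is tame whenever it is square-integrable, is measurable with respect to $\cZ_\bv\vee\cT$, and satisfies $T^uF=\sigma_uF$ for $u\in H$, with a tame unitary cocycle $\sigma$.

By Lemma \ref{choice} we may pass to an extension carrying a $U(N)$-valued function $\tilde F$ with $T^u\tilde F=\sigma_u\tilde F$ for $u\in H$. From now on $\cT$ and $\cZ_\bv$ refer to this extension; the hypotheses on $F$ still hold. The function $\tilde F^{-1}F$ is $H$-invariant, hence tame.

\smallskip
\emph{Step 2: a group extension.} Let $\rho_x$ be the conditional law of $\tilde F$ given $\cT$. Then $\rho_{T^ux}=\sigma_u(x)\rho_x$ for $u\in H$. So the measure $\rho'_x=\tilde F(x)^{-1}\rho_x$ is an $H$-invariant function of $x$, and is therefore $\cT$-measurable. This means that $g^{-1}\rho_x=\rho_x'$ for $\rho_x$-almost every $g$, and by continuity for all $g\in\supp\rho_x$. Hence $\rho'_x$ is invariant under left translation by every element of its support. So it is the Haar measure of a closed subgroup $K_x$, which is an $H$-invariant function of $x$.

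The group $U(N)$ has only countably many conjugacy classes of closed subgroups \cite{P}. It therefore suffices to work on an $H$-invariant set $X_K$ on which $K_x=c(x)Kc(x)^{-1}$, for a fixed $K$ and an $H$-invariant function $c$. Choose a tame function $\gamma$ with $\gamma(x)\in\supp\rho_x$, and put
$$\xi=c^{-1}\gamma^{-1}\tilde Fc\qquad\text{on }X_K.$$
Conditionally on $\cT$, the function $\xi$ is Haar distributed on $K$. For $u\in H$ we have $T^u\xi=\sigma_u'\xi$, with $\sigma'_u$ tame and $K$-valued. On $X_K$, the function $F$ is measurable with respect to $\cT$ and $\xi$.

\smallskip
\emph{Step 3: commutators.} Let $\mathcal A$ be the algebra of bounded functions that vanish off $X_K$ and are measurable with respect to $\cT$ and $\xi$. For $g\in K$, the substitution $\xi\mapsto\xi g$ defines an automorphism $\mathsf R_g$ of $\mathcal A$. It commutes with $T^u$ for $u\in H$, and it does not change conditional expectations onto $\cT$. So for $f,f'\in\mathcal A$ and all $n$ and $i$, the function
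$$T^{nv_i}f\cdot f'-T^{nv_i}\mathsf R_gf\cdot\mathsf R_gf'$$
has conditional expectation zero onto $\cT$. By \eqref{lowerbox}, (B2) and (B3), the integral $\int\bigotimes_\omega f_\omega\,d\mu_\bv$, with all $f_\omega\in\mathcal A$, is unchanged when $\mathsf R_g$ is applied to the two functions on any one edge of the cube.

Since $s\geq2$, two different edges meet at the vertex $0$. Apply $\mathsf R_g$ on the first and $\mathsf R_{g'}$ on the second, and then apply their inverses in the same order. The net effect is to apply a commutator to $f_0$ alone. So the integral is unchanged when $f_0$ is averaged over the closure $K'$ of the commutator subgroup of $K$.

Let $\varpi$ be a matrix coefficient of an irreducible representation of $K$ of dimension greater than one. Such a representation has no non-zero $K'$-fixed vector, so $\varpi$ averages to zero over $K'$. Therefore
\begin{equation}\label{nonab}
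\nn{\psi\one_{X_K}\varpi(\xi)}_\bv=0\qquad\text{for all bounded tame }\psi.
\end{equation}

\smallskip
\emph{Step 4: characters.} Expand a component of $\one_{X_K}F$ by the Peter--Weyl theorem, as a series in the matrix coefficients of $\xi$ with tame coefficients. This component lies in $L^2(\cZ_\bv\vee\cT)$. By \eqref{orth} and \eqref{nonab}, only one-dimensional representations $\chi$ occur.

For such a $\chi$, define $k$ by $e(k)=\chi(\xi)$ on $X_K$, and $k=0$ elsewhere. Then $\partial_uk$ is tame for $u\in H$. Let $E$ be given by Lemma \ref{circle}. By \eqref{orth}, the coefficient of $\chi(\xi)$ vanishes outside $E$. On $E$ the function $\chi(\xi)$ is tame. Every term of the series is thus tame, and so is $F$.
\end{proof}

\subsection{Freezing the remainder}

\begin{proof}[Proof of Theorem \ref{ergodic}]
Let $\X$ be a $\Z^d$-system, and let $\Y=(Y,\nu,T)$ be the factor defined by $\cT$. Write $\mu=\int\mu_y\,d\nu(y)$.

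Let $f$ be bounded, with $\E(f|\cT)=0$. By Proposition \ref{box}, $\nn f_\bv=0$ for every tuple $\bv$ of non-zero vectors. By \eqref{cs} and \eqref{Vv}, it follows that $f(x_w)$ is orthogonal, under $\mu^F$, to every product of bounded functions of the other coordinates. Replacing the functions by their conditional expectations one at a time, we obtain
\begin{equation}\label{indep}
\mu^F(x_v\in A_v\text{ for all }v\in P)=\int\prod_{v\in P}\mu_{y_v}(A_v)\,d\nu^F.
\end{equation}

By Proposition \ref{tame}, $\Y$ has a specialization $(\Y',\theta_Y)$ in which all functions on $Y$ are rational. Choose a measurable map $\zeta\colon Y\times[0,1]\to X$ such that $\zeta(y,\cdot)$ sends Lebesgue measure to $\mu_y$. Let $\X'=\Y'\times[0,1]$, with the trivial action on $[0,1]$, and define
$$\theta(y',t)=\zeta(\theta_Y(y'),t).$$
This map is measure-preserving, and every function on $X$ is rational in $\X'$.

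To see that $\X'$ is a specialization, let $(A_v)_{v\in P}$ be rare in $\X$. By \eqref{indep}, the sets $B_v=\{y:\mu_y(A_v)>0\}$ form a rare family in $\Y$. So $\bigcap_vT'^{-v}\theta_Y^{-1}B_v$ is null. Up to a null set, $\theta(y',t)\in A_v$ implies $\theta_Y(y')\in B_v$. Hence $\bigcap_vT'^{-v}\theta^{-1}A_v$ is null too.

We have shown that every $\Z^d$-system has a specialization in which all of its functions are rational. This applies in particular to every specialization of a given system. So all functions on $\Z^d$-systems are tame, which closes the induction on $d$.
\end{proof}

\end{document}
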